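\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sample}{\textnormal{\textsf{Sample}}}
\newcommand{\splice}{\textnormal{\textsf{Splice}}}
\newcommand{\Paths}{\operatorname{Paths}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\err}{\operatorname{err}}

\title{The critical Ising model: derandomising a local sampler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme (FPTAS) for the zero-field Ising partition function on graphs of maximum degree $\Delta\ge3$ whenever $(\Delta-1)\tanh|\beta|\le 1$. This includes the critical temperature, where the existence of an FPTAS was open. The exponent of the running time does not depend on $\Delta$, and the couplings may vary in size and sign. We also give an FPTAS for the number of bases of a bicircular matroid. Both algorithms come from derandomising a local cycle-popping sampler that runs for polynomially many steps.
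\end{abstract}

\maketitle

\section{Introduction}

For two-spin systems, the complexity of approximate counting is closely tied to the uniqueness threshold on the regular tree. Following Weitz \cite{Wei06}, deterministic algorithms have been found for parameters at any fixed distance inside the uniqueness region. They inspect structures of logarithmic size, and rely on exponential decay to ignore the rest of the instance. At the threshold itself the exponential decay is lost.

Local samplers, introduced by Anand and Jerrum \cite{AJ22}, are one source of such algorithms. A local sampler resolves a single variable without generating a whole configuration. If it can be truncated after $O(\log n)$ random bits, then trying all values of these bits gives a deterministic estimate \cite{FGWWY23}. Anand, Freifeld, Guo, Wang, and Wang \cite{AFGWW25} brought this approach to the popping algorithms of partial rejection sampling \cite{Wil96,CPP02,GJL19}. Their sampler for sink-free orientations grows one path, backtracks whenever it pops a sink, and stops as soon as the answer is determined, for example on reaching an unconstrained vertex. We apply this idea to the Ising model.

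Let $G=(V,E)$ be a loopless graph with $n$ vertices and $m$ edges, and let $\beta_e\in\mathbb R$ be the coupling on the edge $e$. With $x_e=\tanh\beta_e$, the zero-field Ising partition function is
\[
 \sum_{\sigma\in\{\pm1\}^V}\exp\Big(\sum_{e=uv\in E}\beta_e\sigma_u\sigma_v\Big)=2^n\Big(\prod_{e\in E}\cosh\beta_e\Big)Z_G(x),
\]
where
\begin{equation}\label{eq:ising}
 Z_G(x):=2^{-n}\sum_{\sigma\in\{\pm1\}^V}\prod_{e=uv\in E}(1+x_e\sigma_u\sigma_v)=\sum_{F\subseteq E\text{ even}}\ \prod_{e\in F}x_e .
\end{equation}
Here $F$ is even if all degrees of $(V,F)$ are even. The last equality, due to van der Waerden, follows by expanding the product. The prefactor is easy to evaluate, so we work with $Z_G(x)$.

For maximum degree $\Delta\ge3$ and a common edge weight $x$, the uniqueness threshold is $|x|=1/(\Delta-1)$. For fixed $\Delta$ and fixed $|x|<1/(\Delta-1)$, an FPTAS follows from correlation decay \cite{ZLB11,SST14} or from zero-freeness \cite{LSS19}. Yin and Zhang \cite{YZ26} recently removed the dependence of the exponent on $\Delta$. Their running time is $(n/\eps)^{O_\delta(1)}$, where $\delta>0$ is a fixed slack from the threshold. For $-1<x<-1/(\Delta-1)$, there is not even a randomised approximation scheme (FPRAS) unless $\mathbf{NP}=\mathbf{RP}$ \cite{SS14,GSV16}.

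At the threshold, efficient randomised algorithms exist. The ferromagnetic case is covered by Jerrum and Sinclair \cite{JS93}, and Chen, Chen, Yin, and Zhang \cite{CCYZ25} proved polynomial mixing of Glauber dynamics for both signs. The latter paper also gives a deterministic algorithm at the threshold for constant $\Delta$, with running time $\exp(O(n^c))$ for some $c<1$. This is the best published deterministic bound that we know of. Miao \cite{Mia26}, after giving a near-linear time sampler for the critical ferromagnet, asks whether that model has an FPTAS for every fixed $\Delta\ge 3$.

We show that it does. Our algorithm also covers the antiferromagnet, mixed signs, and unbounded degrees.

\subsection{Our contribution and technique overview}

After splitting vertices, we may assume that all degrees are at most $3$, so that an even subgraph is a union of disjoint cycles. We delete the edges one at a time and estimate the factor by which each deletion changes the partition function. As in \cite{AFGWW25}, this is done by a sampler that maintains a single path. The path is extended by a non-backtracking random walk. When it closes a cycle, the cycle is popped and a sign is flipped. The run ends when the walk reaches a deleted edge.

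At criticality we can only truncate this sampler after polynomially many steps, so its random choices cannot be enumerated. What we use instead is that a run depends on the set of deleted edges only through the time at which it stops. Hence one list of recorded runs can serve many deleted sets. We build such lists for increasing time horizons. Each list is obtained by splicing earlier lists and then thinning the result to polynomial size.

The thinned list need not be accurate for every deleted set. We show that it suffices to be accurate on average, under an explicit measure of polynomial total mass that comes from loop-erased random walk. To thin deterministically, we need to know how likely this walk is to avoid a given set. We approximate these quantities by a second thinning procedure, which requires only Green's functions of an ordinary Markov chain.

We call $\widetilde Z$ an \emph{$\eps$-approximation} to $Z>0$ if $|\widetilde Z/Z-1|\le\eps$. All numerical inputs are rational, and running times count bit operations.

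\begin{theorem}[the critical Ising model]\label{thm:critical}
There is a deterministic algorithm that, given $\Delta\ge3$, a graph $G$ of maximum degree at most $\Delta$, weights with $|x_e|\le1/(\Delta-1)$ for all $e$, and $0<\eps<1$, outputs an $\eps$-approximation to $Z_G(x)$. Its running time is bounded by a polynomial in the input length and $1/\eps$ that does not depend on $\Delta$.
\end{theorem}

Together with \cite{SS14,GSV16}, this completes the classification of the zero-field antiferromagnet. Assuming $\mathbf{NP}\neq\mathbf{RP}$, for each $\Delta\ge3$ and rational $x\in(-1,0]$, an FPTAS exists if and only if $|x|\le1/(\Delta-1)$. Theorem~\ref{thm:critical} also removes the dependence of the exponent on $\delta$ from the Ising result of \cite{YZ26}.

The degree bound enters only through a spectral condition. Replace each edge by two opposite arcs carrying its weight. The \emph{non-backtracking matrix} $B_x$ is indexed by arcs. We set $B_x(a,b)=x_b$ if $b$ starts where $a$ ends and is not the reverse of $a$, and $B_x(a,b)=0$ otherwise. For a matrix $A$, write $|A|$ for its entrywise absolute value and $\rho(A)$ for its spectral radius.

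\begin{theorem}[spectral condition]\label{thm:spectral}
There is a deterministic algorithm that, given $0<\eps,\kappa<1$, a graph $G$, and weights with $\rho(|B_x|)\le1$ and $|x_e|\le1-\kappa$ for all $e$, outputs an $\eps$-approximation to $Z_G(x)$ in time polynomial in the input length, $1/\kappa$, and $1/\eps$.
\end{theorem}

The method is not specific to spin systems. The \emph{bicircular matroid} of a multigraph has as independent sets those edge sets in which every component contains at most one cycle. Counting its bases is $\#\mathbf P$-hard \cite{GN06}, and Guo and Jerrum \cite{GJ21} gave an FPRAS based on cycle popping. We obtain a deterministic counterpart.

\begin{theorem}[bicircular matroids]\label{thm:bicircular}
There is a deterministic algorithm that, given any multigraph and $0<\eps<1$, outputs an $\eps$-approximation to the number of bases of its bicircular matroid in time polynomial in the size of the multigraph and $1/\eps$.
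\end{theorem}

Several ingredients are borrowed. Telescoping over relaxed instances, popping along one path, and stopping early follow \cite{AFGWW25}. The identity behind our sampler is a form of Viennot's correspondence between walks and heaps of cycles \cite{Vie86}. Helmuth used heaps to express Ising correlations by non-backtracking walks \cite{Hel14}, and studied walks weighted by their erased loops \cite{Hel16}. Mann \cite{Man26} uses the same correspondence in algorithms for permanents. Splitting vertices to reach degree $3$ goes back to Fisher \cite{Fis66}.

The thinning step is a deterministic version of Maurey's sampling lemma \cite{Pis81}. Yin and Zhang \cite{YZ26} use it to compress a counting recursion, and theirs is the closest earlier work. They measure errors under a Markov chain on recursion histories. A high-temperature condition makes these errors contract, and analytic extrapolation then reaches the target temperature. The extrapolation is the source of the exponent's dependence on the slack. Our two new steps avoid both contraction and extrapolation. Lemma~\ref{lem:errors} shows that errors merely add up when the compressed objects are runs of the sampler. Lemma~\ref{lem:avoid} makes compression possible under the resulting measure, which is not Markovian.

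Section~\ref{sec:sampler} describes the sampler and Section~\ref{sec:analysis} analyses it. We derandomise it in Section~\ref{sec:derand} and deduce the three theorems in Section~\ref{sec:apps}. Section~\ref{sec:conclusion} lists what remains open.

\section{A local sampler for cycle models}\label{sec:sampler}

We work in a setting that covers both applications. Let $\Sigma$ be a set of $N$ \emph{states}, partitioned into \emph{sites}, and let $[a]$ be the site containing $a$. For the Ising model, states will be arcs and sites will be edges.

A \emph{blocked set} is a union of sites. A \emph{call} is a pair $(a,S)$, where $S$ is a blocked set and $a\notin S$. A \emph{walk} is a nonempty sequence $\omega=(\omega_0,\dots,\omega_\ell)$ of states, and its weight under a matrix $A$ is $A(\omega):=\prod_{i=1}^\ell A(\omega_{i-1},\omega_i)$. A \emph{path} is a walk whose states lie in distinct sites. Let $\Paths_S(a)$ be the set of paths that start at $a$ and avoid $S$. We write $S+a$ for $S\cup[a]$, and $S+\gamma$ for the union of $S$ and all sites met by $\gamma$.

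\begin{definition}\label{def:model}
A \emph{cycle model} consists of a matrix $A\in\mathbb R^{\Sigma\times\Sigma}$ with $A(a,b)=0$ for $b\in[a]$, a function $\theta:\Sigma^3\to[-1,1]$, and a real function $Z$ on blocked sets. We require that $Z(\Sigma)=1$ and that, for every call $(a,S)$,
\begin{equation}\label{eq:deletion}
 Z(S)=Z(S+a)-\sum_{\substack{\gamma=(\gamma_0,\dots,\gamma_k)\in\Paths_S(a)\\ k\ge1}}\theta(a,\gamma_1,\gamma_k)\,A(\gamma)A(\gamma_k,a)\,Z(S+\gamma).
\end{equation}
\end{definition}

One should think of $Z(S)$ as a sum over families of disjoint cycles avoiding $S$. Equation \eqref{eq:deletion} separates the families according to the cycle through $[a]$. All our results follow from the next theorem.

\begin{theorem}[cycle models]\label{thm:cycle}
There is a deterministic algorithm that, given the sites, $A$, and $\theta$ of a cycle model, and $0<\eta,\eps<1$ with $\rho(|A|)\le1-\eta$, outputs an $\eps$-approximation to $Z(\emptyset)$ in time polynomial in the input length, $1/\eta$, and $1/\eps$.
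\end{theorem}

The polynomial dependence on $1/\eta$ is what will let us reach the critical point.

We first normalise $A$. The vector
\[
 h=\Big(I-\frac{|A|}{1-\eta/2}\Big)^{-1}\one=\sum_{k\ge0}\Big(\frac{|A|}{1-\eta/2}\Big)^k\one
\]
is positive, is computable in polynomial time, and satisfies $|A|h\le(1-\eta/2)h$. Replacing $A(a,b)$ by $A(a,b)h(b)/h(a)$ does not change the weight of any closed walk, so it preserves \eqref{eq:deletion}. After halving $\eta$, we may therefore assume, until the end of Section~\ref{sec:derand}, that $P:=|A|$ satisfies
\begin{equation}\label{eq:damped}
 \sum_{b\in\Sigma}P(a,b)\le1-\eta\qquad\text{for all }a\in\Sigma.
\end{equation}
By \emph{the chain} we mean the Markov chain that moves from $a$ to $b$ with probability $P(a,b)$ and dies with the remaining probability.

Choose one state from each site, say $a_1,\dots,a_q$, and let $S_i=[a_1]\cup\dots\cup[a_i]$. We will see that $Z$ is positive. Hence
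\begin{equation}\label{eq:telescope}
 Z(\emptyset)=\prod_{i=1}^q\frac{Z(S_{i-1})}{Z(S_{i-1}+a_i)},
\end{equation}
and it is enough to estimate $Z(S)/Z(S+a)$ for a given call. We use Algorithm~\ref{alg:sample} for this purpose.

\begin{algorithm}[ht]
\caption{$\sample(a,S)$}\label{alg:sample}
\KwIn{a call $(a,S)$}
\KwOut{$\bot$, or an outcome $(s,u,w)$ with $w\in S$ together with a weight $W\in[-1,1]$}
$\gamma\gets(a)$ and $W\gets1$\;
\For{$s=1,2,\dots$}{
 let $u$ be the last state of $\gamma$\;
 draw $w$ with probability $P(u,w)$; with the remaining probability \Return $\bot$\;
 $W\gets W\cdot\sgn A(u,w)$\;
 \lIf{$w\in S$}{\Return $(s,u,w)$ with weight $W$}
 \uIf{$w=\gamma_i$ for some $i$}{
   $W\gets W\cdot\theta(\gamma_i,\gamma_{i+1},u)$\;
   pop the cycle: $\gamma\gets(\gamma_0,\dots,\gamma_i)$\;
 }
 \uElseIf{$w\in[\gamma_i]$ for some $i$}{\Return $\bot$\;}
 \Else{append $w$ to $\gamma$\;}
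}
\end{algorithm}

The sequence $\gamma$ is always a path. Since $P(u,u)=0$, the state $\gamma_{i+1}$ exists whenever a cycle is popped. Define
\begin{align}
 K_S^a(s,u,w)&:=\mathbf E\big[W\cdot\one[\sample(a,S)\text{ has outcome }(s,u,w)]\big],\notag\\
 r_S^a(j)&:=\sum_{b\notin S+a}\ \sum_{c\in\Sigma}A(a,b)\,\theta(a,b,c)\,K_{S+a}^b(j-1,c,a).\label{eq:r}
\end{align}
Here and below, an entry whose time coordinate is not positive is zero.

\begin{lemma}[first return]\label{lem:renewal}
For every call $(a,S)$, $s\ge1$, $u\in\Sigma$, and $w\in S$,
\begin{equation}\label{eq:renewal}
\begin{split}
 K_S^a(s,u,w)={}&\one[s=1,u=a]A(a,w)+\sum_{b\notin S+a}A(a,b)K_{S+a}^b(s-1,u,w)\\
 &+\sum_{j\ge2}r_S^a(j)K_S^a(s-j,u,w).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The first term accounts for runs that enter $S$ at the first step. Any other run that survives the first step moves to some $b\notin S+a$. From then until it draws a state of $S+a$, it is a run of $\sample(b,S+a)$ with $a$ placed in front of the path and the weight multiplied by $\sgn A(a,b)$. In particular, $\gamma_1=b$ throughout this period.

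Suppose this inner run has outcome $(j-1,c,w')$. If $w'\in S$, the outer run stops as well, which gives the second term. If $w'\in[a]\setminus\{a\}$, the outer run returns $\bot$. If $w'=a$, the weight is multiplied by $\theta(a,b,c)$ and the path is reset to $(a)$ after $j$ steps. What follows is an independent run of $\sample(a,S)$, which gives the third term.
\end{proof}

\section{Analysis of the local sampler}\label{sec:analysis}

For a set or walk $U$, let $\chi_S(U)$ be $1$ if $U$ avoids $S$, and $0$ otherwise. For a call $(a,S)$, define
\[
 g(a,S):=\sum_{\omega\text{ from }a\text{ to }a}P(\omega)\chi_S(\omega),\qquad
 L(a,S):=\sum_{\omega\text{ from }a}P(\omega)\chi_S(\omega),
\]
where both sums include the walk $(a)$. Let $P_S$ be the restriction of $P$ to $\Sigma\setminus S$. Then $g(a,S)$ is a diagonal entry of $(I-P_S)^{-1}$ and $L(a,S)$ is a row sum, so both can be computed exactly in polynomial time. By \eqref{eq:damped},
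\begin{equation}\label{eq:gL}
 1\le g(a,S)\le L(a,S)\le1/\eta.
\end{equation}

\begin{lemma}[truncation and return bounds]\label{lem:trunc}
For every call $(a,S)$ and every integer $T\ge0$,
\[
 \sum_{s>T}\sum_{u,w}|K_S^a(s,u,w)|\le(1-\eta)^T
 \qquad\text{and}\qquad
 \sum_j|r_S^a(j)|\le1-\frac1{g(a,S)}\le1-\eta.
\]
\end{lemma}

\begin{proof}
The states drawn by Algorithm~\ref{alg:sample} follow the chain until the algorithm stops, and $|W|\le1$. Thus $|K_S^a(s,u,w)|$ is at most the probability that the chain started at $a$ first enters $S$ at step $s$, by moving from $u$ to $w$. The first bound now follows from \eqref{eq:damped}.

Applying the same observation in \eqref{eq:r} shows that $\sum_j|r_S^a(j)|$ is at most the probability $p$ that the chain returns to $a$ before entering $S$. Since $g(a,S)=1/(1-p)$, the second bound follows from \eqref{eq:gL}.
\end{proof}

\begin{lemma}[correctness of Algorithm~\ref{alg:sample}]\label{lem:correct}
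The function $Z$ is positive, and for every call $(a,S)$,
\begin{equation}\label{eq:ratio}
 \frac{Z(S)}{Z(S+a)}=1-\sum_jr_S^a(j)\ge\eta.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|\Sigma\setminus S|$, and prove at the same time that, for $u\in\Sigma$ and $w\in S$,
\begin{equation}\label{eq:exit}
 \sum_sK_S^a(s,u,w)=\sum_{\substack{\gamma\in\Paths_S(a)\\ \gamma\text{ ends at }u}}A(\gamma)A(u,w)\frac{Z(S+\gamma)}{Z(S)}.
\end{equation}
All sums converge absolutely by Lemma~\ref{lem:trunc}. For $S=\Sigma$ we have $Z(S)=1$ and there are no calls.

Now fix a call $(a,S)$. The paths in $\Paths_S(a)$ other than $(a)$ are obtained by placing $a$ in front of a path in $\Paths_{S+a}(b)$, for some $b\notin S+a$. Substitute \eqref{eq:exit} for the calls $(b,S+a)$ into \eqref{eq:r}. This shows that $\sum_jr_S^a(j)$ is the sum in \eqref{eq:deletion} divided by $Z(S+a)$, which proves the equality in \eqref{eq:ratio}. The inequality, and hence $Z(S)>0$, follows from Lemma~\ref{lem:trunc}.

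Finally, sum \eqref{eq:renewal} over $s$ and move the last term to the left. By \eqref{eq:ratio} and the induction hypothesis,
\[
 \frac{Z(S)}{Z(S+a)}\sum_sK_S^a(s,u,w)=\sum_{\substack{\gamma\in\Paths_S(a)\\ \gamma\text{ ends at }u}}A(\gamma)A(u,w)\frac{Z(S+\gamma)}{Z(S+a)},
\]
which is \eqref{eq:exit}.
\end{proof}

Next we define the measure under which errors will be averaged. For a function $f$ on calls, let
\[
 (Qf)(a,S):=g(a,S)\sum_{b\notin S+a}P(a,b)f(b,S+a).
\]
The operator $Q$ has nonnegative entries. It enlarges the blocked set, so $Q^N=0$. Consequently the equation $Y=gf+QY$, where $gf$ is the pointwise product, has the unique solution $Y=\sum_{k<N}Q^k(gf)$. Given an initial call $(o,R)$, define a nonnegative measure $\nu$ on calls by
\begin{equation}\label{eq:nu}
 \nu(f)=\sum_{(a,S)}\nu(a,S)f(a,S):=\sum_{k=0}^{N-1}\big(Q^k(gf)\big)(o,R).
\end{equation}
When all sites are singletons, expanding \eqref{eq:nu} gives the classical product of Green's functions for loop-erased random walk \cite[Chapter~9]{LL10}. We will only need the definition.

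\begin{lemma}[total mass]\label{lem:mass}
We have $L\ge g+QL$, and the total mass of $\nu$ is at most $1/\eta$.
\end{lemma}

\begin{proof}
Cut a walk from $a$ at its last visit to $a$. This writes it uniquely as a closed walk at $a$, followed either by nothing, or by one step and a walk that avoids $a$. Keeping only the cases in which the latter walk avoids all of $[a]$ gives $L\ge g+QL$. By iteration, $\nu(1)\le L(o,R)\le1/\eta$.
\end{proof}

\section{Derandomising the local sampler}\label{sec:derand}

Fix an initial call $(o,R)$, its measure $\nu$, and a time horizon $T\ge1$. Let $\mathcal O=\{1,\dots,T\}\times\Sigma\times\Sigma$. For $0\le t\le T$, let $K^a_{S,t}\in\mathbb R^{\mathcal O}$ agree with $K_S^a$ at times $s\le t$ and vanish at later times. Our aim is to approximate $K^o_{R,T}$ in the $\ell_1$ norm.

We need two tools. The first is Maurey's lemma in the algorithmic form used in \cite{YZ26}, adapted to inexact inner products. Inner products in this section may be degenerate.

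\begin{lemma}[thinning]\label{lem:thin}
Let $v_1,\dots,v_J$ be vectors in a real inner product space with $\|v_i\|^2\le C$. Suppose we are given a probability vector $p$, an integer $M\ge1$, and a matrix $\Gamma$ with $|\Gamma_{ij}-\langle v_i,v_j\rangle|\le\delta$ for all $i,j$. In deterministic time polynomial in $M$ and the input length, we can find indices $i_1,\dots,i_M$ such that
\[
 \Big\|\frac1M\sum_{k=1}^Mv_{i_k}-\sum_{i=1}^Jp_iv_i\Big\|^2\le\frac CM+8\delta.
\]
\end{lemma}

\begin{proof}
For any choice of indices, let $c$ be their empirical distribution minus $p$. Since $\|c\|_1\le2$, the left-hand side differs from $c^{\mathsf T}\Gamma c$ by at most $4\delta$. If the indices are drawn independently from $p$, the left-hand side has expectation at most $C/M$. Thus $\mathbf E[c^{\mathsf T}\Gamma c]\le C/M+4\delta$.

The form $c^{\mathsf T}\Gamma c$ is a sum of terms that each involve at most two of the indices, so its conditional expectations can be computed in polynomial time. Fix the indices one by one, never increasing the conditional expectation.
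\end{proof}

The second tool gives access to $\nu$. Its proof is postponed to Section~\ref{sec:avoid}.

\begin{lemma}[avoidance]\label{lem:avoid}
Given $z\in\Sigma$, $U\subseteq\Sigma$, and $0<\delta<1$, the quantity
\[
 \alpha_z(U):=\sum_{S}\nu(z,S)\chi_S(U)
\]
can be computed deterministically to additive error $\delta$, in time polynomial in the input length, $1/\eta$, and $1/\delta$.
\end{lemma}

A \emph{transcript} from $a$ with horizon $t$ is a walk $(\omega_0,\dots,\omega_\ell)$ with $\omega_0=a$ and $\ell\le t$, together with weights $W_0=1$ and $W_1,\dots,W_\ell\in[-1,1]$. It stands for a run of the sampler in which nothing is blocked.

A transcript $\tau$ from $a$ can be replayed against any blocked set $S\not\ni a$, giving a vector $\Phi_S(\tau)\in\mathbb R^{\mathcal O}$. If $s$ is the first index with $\omega_s\in S$, this vector has entry $W_s$ at $(s,\omega_{s-1},\omega_s)$ and is zero elsewhere. If there is no such index, it is zero. In both cases
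\begin{equation}\label{eq:normalised}
 \|\Phi_S(\tau)\|_1\le1.
\end{equation}

For each $a\in\Sigma$ and $0\le t\le T$ we will construct a list $D_{a,t}$ of $M$ transcripts from $a$ with horizon $t$. The list $D_{a,0}$ consists of copies of the trivial transcript $(a)$. For $t\ge1$, the list is selected from the possible outputs of Algorithm~\ref{alg:splice}, which imitates the proof of Lemma~\ref{lem:renewal}.

\begin{algorithm}[ht]
\caption{$\splice(a,t)$}\label{alg:splice}
\KwIn{a state $a$, a horizon $t\ge1$, and all lists $D_{b,t'}$ with $t'<t$}
\KwOut{a random transcript $\tau=(\omega,W)$ from $a$ with horizon $t$}
draw $b$ with probability $P(a,b)$; with the remaining probability \Return $(a)$\;
draw $\tau'$ uniformly from $D_{b,t-1}$\;
let $\tau$ be $a$ followed by $\tau'$, with the weights of $\tau'$ multiplied by $\sgn A(a,b)$\;
\lIf{$\omega_j\notin[a]$ for all $j\ge1$}{\Return $\tau$}
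let $j\ge2$ be the first positive index with $\omega_j\in[a]$\;
\lIf{$\omega_j\ne a$}{\Return the part of $\tau$ with indices less than $j$}
delete the part of $\tau$ after index $j$, and set $W_j\gets W_j\cdot\theta(a,b,\omega_{j-1})$\;
draw $\tau''$ uniformly and independently from $D_{a,t-j}$\;
continue $\tau$ from index $j$ along $\tau''$, with the weights of $\tau''$ multiplied by $W_j$\;
\Return $\tau$\;
\end{algorithm}

The output distribution of $\splice(a,t)$ has at most $1+NM^2$ atoms and can be written down explicitly. For a call $(a,S)$, define
\[
 X^a_{S,t}:=\frac1M\sum_{\tau\in D_{a,t}}\Phi_S(\tau),\qquad
 \widetilde X^a_{S,t}:=\mathbf E\big[\Phi_S(\splice(a,t))\big],\qquad
 e(a,S):=\sum_{t=1}^T\big\|X^a_{S,t}-\widetilde X^a_{S,t}\big\|_1 .
\]
Thus $e(a,S)$ is the error introduced by thinning the lists at $a$, as seen by $S$.

\begin{lemma}[errors add up]\label{lem:errors}
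For any choice of the lists, $\|X^o_{R,T}-K^o_{R,T}\|_1\le\nu(e)$.
\end{lemma}

\begin{proof}
Fix a call $(a,S)$ and $1\le t\le T$. We claim that, for $w\in S$,
\begin{equation}\label{eq:splice}
\begin{split}
 \widetilde X^a_{S,t}(s,u,w)={}&\one[s=1,u=a]A(a,w)+\sum_{b\notin S+a}A(a,b)X^b_{S+a,t-1}(s-1,u,w)\\
 &+\sum_{j=2}^t\widehat r(j)X^a_{S,t-j}(s-j,u,w),
\end{split}
\end{equation}
where
\[
 \widehat r(j):=\sum_{b\notin S+a}\sum_cA(a,b)\,\theta(a,b,c)\,X^b_{S+a,t-1}(j-1,c,a).
\]
Indeed, the case $b\in S$ in Algorithm~\ref{alg:splice} gives the first term. If $b\notin S+a$, consider the first entry of $\tau'$ into $S+a$. If it lies in $S$, it precedes every change made to $\tau$, and we get the second term. If it is at $a$, the first entry into $S$ is determined by $\tau''$, and independence gives the third term. In all other cases the output avoids $S$.

By Lemma~\ref{lem:renewal}, equation \eqref{eq:splice} also holds with $K$ in place of $X$ and $\widetilde X$, and with $r_S^a$ in place of $\widehat r$. (For $s>t$ both sides vanish.) Put $d^b=X^b_{S+a,t-1}-K^b_{S+a,t-1}$. Subtracting the two equations gives, for $w\in S$,
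\begin{align*}
 (\widetilde X^a_{S,t}-K^a_{S,t})(s,u,w)={}&\sum_{b\notin S+a}A(a,b)\,d^b(s-1,u,w)\\
 &+\sum_{j=2}^t\big(\widehat r(j)-r_S^a(j)\big)X^a_{S,t-j}(s-j,u,w)\\
 &+\sum_{j=2}^tr_S^a(j)\,(X^a_{S,t-j}-K^a_{S,t-j})(s-j,u,w).
\end{align*}
For $w\notin S$ the left-hand side is zero.

Let $\err(a,S):=\max_{0\le t'\le T}\|X^a_{S,t'}-K^a_{S,t'}\|_1$. We sum the absolute values of the three lines over $s$, $u$, and $w\in S$. By \eqref{eq:normalised} and $|\theta|\le1$, the first two lines contribute at most
\[
 \sum_{b\notin S+a}P(a,b)\Big(\sum_{s,u}\sum_{w\in S}|d^b(s,u,w)|+\sum_{s,c}|d^b(s,c,a)|\Big)
 \le\sum_{b\notin S+a}P(a,b)\err(b,S+a).
\]
No entry of $d^b$ is counted twice here, because $a\notin S$. By Lemma~\ref{lem:trunc}, the third line contributes at most $(1-1/g(a,S))\err(a,S)$.

Now add $\|X^a_{S,t}-\widetilde X^a_{S,t}\|_1\le e(a,S)$ and maximise over $t$, noting that $X^a_{S,0}=K^a_{S,0}=0$. We obtain
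\[
 \err(a,S)\le e(a,S)+\sum_{b\notin S+a}P(a,b)\err(b,S+a)+\Big(1-\frac1{g(a,S)}\Big)\err(a,S).
\]
This rearranges to $\err\le ge+Q\err$. Since $Q$ is nonnegative and $Q^N=0$, iteration gives $\err(o,R)\le\nu(e)$.
\end{proof}

The bound \eqref{eq:normalised} holds for every $S$, including those on which the lists are inaccurate. This is why the proof needs no contraction. It remains to choose lists for which $\nu(e)$ is small.

\begin{lemma}[deterministic simulation]\label{lem:simulate}
Given $(o,R)$, $T$, and $0<\zeta<1$, we can compute a vector within $\ell_1$ distance $\zeta$ of $K^o_{R,T}$ deterministically, in time polynomial in the input length, $T$, $1/\eta$, and $1/\zeta$.
\end{lemma}

\begin{proof}
Set $M=\lceil2N^4T^3/(\eta\zeta)^2\rceil$ and construct the lists in increasing order of $t$. To construct $D_{a,t}$, associate with each possible output $\tau$ of $\splice(a,t)$ the vector $v_\tau=(\Phi_S(\tau))_{S\not\ni a}$, and use the inner product
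\[
 \langle v_\tau,v_{\tau'}\rangle=\sum_S\nu(a,S)\,\Phi_S(\tau)\cdot\Phi_S(\tau').
\]
By \eqref{eq:normalised} and Lemma~\ref{lem:mass}, $\|v_\tau\|^2\le1/\eta$.

For transcripts $\tau=(\omega,W)$ and $\tau'=(\omega',W')$, let $U_s=\{\omega_i,\omega'_i:i<s\}$. If $\omega_s=\omega'_s$, then both walks first enter $S$ at time $s$ exactly when $S$ avoids $U_s$ and contains $\omega_s$. Hence
\[
 \langle v_\tau,v_{\tau'}\rangle=\sum_{s\,:\,(\omega_{s-1},\omega_s)=(\omega'_{s-1},\omega'_s)}W_sW'_s\big(\alpha_a(U_s)-\alpha_a(U_s\cup\{\omega_s\})\big),
\]
where $s$ ranges over the positive indices present in both transcripts. Using Lemma~\ref{lem:avoid} with error $1/(16TM)$, we obtain every inner product to error $1/(8M)$. Apply Lemma~\ref{lem:thin} to the output distribution of $\splice(a,t)$, and let $D_{a,t}$ be the selected transcripts. Then
\[
 \sum_S\nu(a,S)\big\|X^a_{S,t}-\widetilde X^a_{S,t}\big\|_2^2\le\frac1{\eta M}+\frac1M\le\frac2{\eta M}.
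\]
Since $|\mathcal O|=TN^2$ and $\nu$ has mass at most $1/\eta$, the Cauchy--Schwarz inequality gives
\[
 \sum_S\nu(a,S)\big\|X^a_{S,t}-\widetilde X^a_{S,t}\big\|_1\le\frac N\eta\sqrt{\frac{2T}M}\le\frac{\zeta}{NT}.
\]
Summing over $a$ and $t$ yields $\nu(e)\le\zeta$. We output $X^o_{R,T}$, which is accurate enough by Lemma~\ref{lem:errors}.

There are $NT$ lists to construct, and each takes $O(TN^2M^4)$ applications of Lemma~\ref{lem:avoid} and one of Lemma~\ref{lem:thin}. The vectors $v_\tau$ are never written down. Up to sign, each transcript weight is a product of at most $T$ values of $\theta$, so all numbers have polynomial length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Let $\zeta=\eps\eta/(4N)$, and choose $T=O(\eta^{-1}\log(1/\zeta))$ with $(1-\eta)^T\le\zeta$. Consider a factor $Z(S)/Z(S+a)$ of \eqref{eq:telescope}. For each $b\notin S+a$, apply Lemma~\ref{lem:simulate} with $(o,R)=(b,S+a)$. By Lemma~\ref{lem:trunc}, the result is within $\ell_1$ distance $2\zeta$ of $K^b_{S+a}$.

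Substitute these estimates into \eqref{eq:r} and \eqref{eq:ratio}. Since $\sum_bP(a,b)\le1$ and $|\theta|\le1$, this gives the factor to additive error $2\zeta$. The factor is at least $\eta$, so its relative error is at most $\eps/(2N)$. There are at most $N$ factors, and so the product of the estimates is an $\eps$-approximation.
\end{proof}

\subsection{Proof of the avoidance lemma}\label{sec:avoid}

We evaluate \eqref{eq:nu} by pushing a weighted set of calls forward through $Q$ and thinning it after each step. This works because the future contribution of a call $(a,S)$ depends on $S$ only through which walks of the chain avoid $S$.

\begin{proof}[Proof of Lemma~\ref{lem:avoid}]
Let $f(a,S)=\one[a=z]\chi_S(U)$, and let $Y$ be the solution of $Y=gf+QY$. Then $\alpha_z(U)=Y(o,R)$.

\emph{Step 1: a formula for $Y$.} Define a $\{0,1\}$-valued function $\varphi$ on walks by induction on their length. Given $\omega=(\omega_0,\dots,\omega_\ell)$, put $a=\omega_0$ and let $i$ be the last index with $\omega_i=a$. If $i=\ell$, set $\varphi(\omega)=\one[a=z]$. Otherwise let $\omega'=(\omega_{i+1},\dots,\omega_\ell)$ and set
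\[
 \varphi(\omega)=\chi_{[a]}(U)\,\chi_{[a]}(\omega')\,\varphi(\omega').
\]
We claim that, for every call,
\begin{equation}\label{eq:Y}
 Y(a,S)=\chi_S(U)\sum_{\omega\text{ from }a}P(\omega)\varphi(\omega)\chi_S(\omega).
\end{equation}
Cutting each walk at its last visit to $a$ turns the right-hand side into
\[
 g(a,S)\Big(\one[a=z]\chi_S(U)+\sum_{b\notin S+a}P(a,b)\,\chi_{S+a}(U)\sum_{\omega'\text{ from }b}P(\omega')\varphi(\omega')\chi_{S+a}(\omega')\Big).
\]
So the right-hand side of \eqref{eq:Y} solves the equation defining $Y$, and the claim follows by uniqueness.

Say that a call $(a,S)$ is \emph{live} if $S\cap U=\emptyset$. By \eqref{eq:Y}, $Y$ vanishes on all other calls. We may therefore assume that $(o,R)$ is live.

\emph{Step 2: thinning a measure on live calls.} For each state $a$, equip the bounded functions on walks from $a$ with the inner product
\[
 \langle\psi,\psi'\rangle_a=\sum_{\omega\text{ from }a}P(\omega)\psi(\omega)\psi'(\omega).
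\]
Every $\{0,1\}$-valued function has squared norm at most $1/\eta$. For live calls $(a,S)$ and $(a,S')$,
\begin{equation}\label{eq:features}
 Y(a,S)=\langle\chi_S,\varphi\rangle_a,\qquad L(a,S)=\langle\chi_S,1\rangle_a,\qquad
 \langle\chi_S,\chi_{S'}\rangle_a=L(a,S\cup S').
\end{equation}
The last quantity can be computed exactly.

Put $\xi=\delta\eta/(3N)$ and $M'=\lceil(\eta\xi)^{-2}\rceil$. Let $\mu'$ be an explicitly given nonnegative measure on live calls. For each $a$ with $m_a:=\sum_S\mu'(a,S)>0$, apply Lemma~\ref{lem:thin} to the vectors $\chi_S$, with probabilities $\mu'(a,S)/m_a$ and exact inner products, to select $M'$ of them. Give each selected call mass $m_a/M'$. The resulting measure $\mu$ has at most $NM'$ atoms, and
\[
 \Big\|\sum_S\big(\mu(a,S)-\mu'(a,S)\big)\chi_S\Big\|_a\le\frac{m_a}{\sqrt{\eta M'}}\qquad\text{for every }a.
\]
Take inner products with $\varphi$ and with $1$, apply the Cauchy--Schwarz inequality, and sum over $a$. By \eqref{eq:features} and $L\ge1$,
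\begin{equation}\label{eq:forward}
 |\mu(Y)-\mu'(Y)|\le\xi\,\mu'(L)\qquad\text{and}\qquad|\mu(L)-\mu'(L)|\le\xi\,\mu'(L).
\end{equation}
The procedure never evaluates $\varphi$.

\emph{Step 3: the algorithm.} Let $\mu_0$ be the unit mass at $(o,R)$. For $k=1,\dots,N$, form $\mu'_k$ as follows. Each atom $(a,S)$ of $\mu_{k-1}$ sends mass $\mu_{k-1}(a,S)g(a,S)P(a,b)$ to every live call of the form $(b,S+a)$. Then thin $\mu'_k$ as in Step 2 to obtain $\mu_k$. The blocked sets grow in every round, so $\mu'_N=\mu_N=0$. We output $\sum_{k<N}\mu_k(gf)$.

By Lemma~\ref{lem:mass}, $\mu'_k(L)\le\mu_{k-1}(QL)\le\mu_{k-1}(L)$. Together with \eqref{eq:forward}, \eqref{eq:gL}, and $\xi\le1/N$, this gives
\[
 \mu'_k(L)\le(1+\xi)^{k-1}/\eta\le3/\eta.
\]
Since $Y=gf+QY$ and $Y$ is supported on live calls, we have $\mu_{k-1}(Y)=\mu_{k-1}(gf)+\mu'_k(Y)$. Summing over $k$ and using \eqref{eq:forward},
\[
 \Big|Y(o,R)-\sum_{k<N}\mu_k(gf)\Big|\le\sum_{k=1}^N|\mu_k(Y)-\mu'_k(Y)|\le\frac{3N\xi}\eta=\delta.
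\]

Each $\mu'_k$ has at most $N^2M'$ atoms and total mass at most $3/\eta$. In one round, a common denominator of the masses is multiplied by $M'$ and by the denominators of polynomially many values of $g$ and $P$. Its length thus increases by at most a fixed polynomial per round. Hence the whole computation takes polynomial time.
\end{proof}

\section{Applications of the local sampler}\label{sec:apps}

In each application we perturb the instance by an inverse polynomial amount. This barely changes the answer, and it supplies the margin $\eta$ needed by Theorem~\ref{thm:cycle}.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
We may assume that $G$ has an edge and no isolated vertices. Let $\Delta$ be its maximum degree.

\emph{Perturbation.} Put $\eta=\eps\kappa/(6m)$ and $y=(1-\eta)x$. For $s=\pm1$,
\[
 \Big|\frac{1+y_es}{1+x_es}-1\Big|\le\frac\eta\kappa=\frac{\eps}{6m}.
\]
All terms of the spin sum in \eqref{eq:ising} are positive, so $1-\eps/6\le Z_G(y)/Z_G(x)\le1+\eps/3$. It therefore suffices to find an $(\eps/3)$-approximation to $Z_G(y)$.

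\emph{Splitting vertices.} Replace each vertex $v$ by a path on $\deg(v)$ vertices, and attach each edge at $v$ to its own vertex of this path. Give the new \emph{inner} edges weight $1$, and keep weight $y_e$ on each original edge. The resulting graph $H$ is simple and has maximum degree at most $3$.

The original edges of an even subgraph of $H$ form an even subgraph of $G$. Conversely, an even subgraph $F$ of $G$ has exactly one even extension to $H$: the $i$-th inner edge at $v$ is included if and only if $F$ contains an odd number of the first $i$ edges at $v$. Thus $Z_G(y)$ is the total weight of the even subgraphs of $H$.

\emph{The cycle model.} Let the states be the $N$ arcs of $H$, with the two arcs of an edge forming a site. Let $A$ be the weighted non-backtracking matrix of $H$, and let $\theta\equiv-1$. Let $Z(S)$ be the total weight of the even subgraphs of $H$ that use no edge of $S$. Then $Z(\Sigma)=1$ and $Z(\emptyset)=Z_G(y)$.

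We verify \eqref{eq:deletion}. As all degrees are at most $3$, every even subgraph of $H$ is a vertex-disjoint union of cycles. An even subgraph containing the edge $[a]$ therefore splits uniquely into a cycle $C$ through $[a]$ and an even subgraph that uses no edge of $C$. Conversely, the union of any such pair is even. It follows that
\[
 Z(S)=Z(S+a)+\sum_{C}\operatorname{weight}(C)\,Z(S+C),
\]
where $C$ ranges over the cycles through $[a]$ that avoid $S$. A path $\gamma\in\Paths_S(a)$ with $A(\gamma)A(\gamma_k,a)\ne0$ is a closed trail of $H$, and hence a cycle, whose weight is $A(\gamma)A(\gamma_k,a)$. Each cycle through $[a]$ has exactly one orientation containing $a$. This proves \eqref{eq:deletion}.

\emph{The spectral radius.} Let $w_k(H)$ be the sum, over non-backtracking walks of $H$ with $k$ arcs, of the product of the absolute weights of these arcs. Define $w_k(G)$ in the same way from $y$. Since $\rho(|B_y|)\le1-\eta$, we have $\limsup_j w_j(G)^{1/j}\le1-\eta$.

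A non-backtracking walk of $H$ cannot turn round on an inner path. So it uses at most $\Delta-1$ inner arcs in a row, and it cannot leave an inner path by the edge through which it entered. If the walk has $k\ge\Delta$ arcs, its original arcs thus form a non-backtracking walk of $G$ with the same weight and at least $\lfloor k/\Delta\rfloor$ arcs. The walk in $H$ is determined by this walk together with its own first and last arcs. Hence
\[
 w_k(H)\le N^2\sum_{j\ge\lfloor k/\Delta\rfloor}w_j(G).
\]
Every entry of $|A|^k$ is at most $w_k(H)$. Taking $k$-th roots and letting $k\to\infty$ gives
\[
 \rho(|A|)\le(1-\eta)^{1/\Delta}\le1-\eta/\Delta.
\]
Since $\Delta/\eta\le6m^2/(\eps\kappa)$, Theorem~\ref{thm:cycle} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Each row of $|B_x|$ has at most $\Delta-1$ nonzero entries, and each is at most $1/(\Delta-1)\le1/2$. Thus $\rho(|B_x|)\le1$, and Theorem~\ref{thm:spectral} applies with $\kappa=1/2$.
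\end{proof}

For bicircular matroids we use the representation of bases by random outgoing edges from \cite{GJ21}.

\begin{proof}[Proof of Theorem~\ref{thm:bicircular}]
Removing the components that are trees does not change the number $\mathcal B$ of bases. If nothing remains, then $\mathcal B=1$. Otherwise let $G=(V,E)$ be the remaining multigraph, with $n$ vertices and $m$ edges. Its bases are the spanning subgraphs in which every component has exactly one cycle, and they have $n$ edges each.

Put $\lambda=\eps/(6n^2)$. Let $d_v$ be the number of edges at $v$, counting each loop once. Independently, each vertex $v$ chooses any given incident edge with probability $1/(d_v+\lambda)$, and chooses nothing with the remaining probability. Direct each chosen edge away from the vertex that chose it. The resulting directed cycles are vertex-disjoint. To each directed cycle on at least two vertices we assign a factor. The factor is $0$ if the cycle consists of two vertices choosing the same edge, and $1/2$ otherwise. For $S\subseteq V$, let $Z(S)$ be the expected product of the factors of the cycles that avoid $S$.

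For $S=\emptyset$, the choices with a nonzero product are orientations of independent sets. A tree component $C$, possibly a single vertex, has $|V(C)|$ such orientations, one for each position of the vertex that chooses nothing. A component with a loop has one orientation. Any other unicyclic component has two, each with factor $1/2$. Therefore
\begin{equation}\label{eq:bicircular}
 Z(\emptyset)\prod_{v\in V}(d_v+\lambda)=\sum_{I\text{ independent}}\ \prod_{\substack{C\text{ a tree component}\\ \text{of }(V,I)}}\lambda|V(C)|.
\end{equation}
An independent set with $k$ tree components has $n-k$ edges, and so arises by deleting $k$ edges from a basis. There are at most $\binom nk\mathcal B$ such sets, each of weight at most $(\lambda n)^k$. Thus \eqref{eq:bicircular} lies between $\mathcal B$ and $(1+\lambda n)^n\mathcal B\le(1+\eps/3)\mathcal B$. It suffices to find an $(\eps/3)$-approximation to $Z(\emptyset)$.

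Take $\Sigma=V$ with singleton sites. For $u\ne v$, let $m_{uv}$ be the number of edges joining them, and put $A(u,v)=m_{uv}/(d_u+\lambda)$. Put $A(u,u)=0$. Set $\theta(a,b,b)=(m_{ab}+1)/(2m_{ab})$ when $a\ne b$ and $m_{ab}\ge1$, and let all other values of $\theta$ be $1/2$.

A path $\gamma=(\gamma_0,\dots,\gamma_k)$ with $\gamma_0=a$ and $k\ge1$ appears as a directed cycle with probability $A(\gamma)A(\gamma_k,a)$. Given that it appears, its expected factor is $1-\theta(a,\gamma_1,\gamma_k)$. For $k=1$, this is because the two vertices choose the same edge with conditional probability $1/m_{a\gamma_1}$. The other cycles depend only on the choices made outside $\gamma$. Finally, the products defining $Z(S)$ and $Z(S+a)$ differ only in the factor of the cycle through $a$, when there is one that avoids $S$. This proves \eqref{eq:deletion}.

Clearly $Z(V)=1$. All row sums of $A$ are at most $1-\lambda/(m+\lambda)$, so Theorem~\ref{thm:cycle} applies with $1/\eta=O(mn^2/\eps)$.
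\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The sub-exponential algorithm of \cite{CCYZ25} also applies to the critical hard-core model, and we do not obtain an FPTAS for that model. Nor do we treat the critical Ising model with arbitrary external fields. Our sampler relies on an expansion into disjoint cycles, which comes from the spin-flip symmetry. Without that symmetry, the natural expansions contain vertices of odd degree, and we do not see how to explore them along a single path.

The two levels of thinning are nested, so the exponent of our running time is large, and we have not tried to reduce it. The critical ferromagnet can be sampled in near-linear time \cite{Mia26}, and it would be interesting to have a deterministic counting algorithm with a small exponent.

Finally, Lemma~\ref{lem:errors} uses the fact that a run ends at its first contact with the blocked set. Other local samplers continue after such a contact and behave differently afterwards. We do not know whether they can also be derandomised when their runs have polynomial length.

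\begin{thebibliography}{AFGWW25}

\bibitem[AFGWW25]{AFGWW25} K.~Anand, G.~Freifeld, H.~Guo, C.~Wang, and J.~Wang. Sink-free orientations: a local sampler with applications. arXiv preprint, February 2025.

\bibitem[AJ22]{AJ22} K.~Anand and M.~Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. \emph{SIAM J. Comput.}, 2022.

\bibitem[CCYZ25]{CCYZ25} X.~Chen, Z.~Chen, Y.~Yin, and X.~Zhang. Rapid mixing at the uniqueness threshold. In \emph{STOC}, 2025. arXiv:2411.03413.

\bibitem[CPP02]{CPP02} H.~Cohn, R.~Pemantle, and J.~Propp. Generating a random sink-free orientation in quadratic time. \emph{Electron. J. Combin.}, 2002.

\bibitem[FGWWY23]{FGWWY23} W.~Feng, H.~Guo, C.~Wang, J.~Wang, and Y.~Yin. Towards derandomising Markov chain Monte Carlo. In \emph{FOCS}, 2023.

\bibitem[Fis66]{Fis66} M.~E. Fisher. On the dimer solution of planar Ising models. \emph{J. Math. Phys.}, 1966.

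\bibitem[GJ21]{GJ21} H.~Guo and M.~Jerrum. Approximately counting bases of bicircular matroids. \emph{Combin. Probab. Comput.}, 2021.

\bibitem[GJL19]{GJL19} H.~Guo, M.~Jerrum, and J.~Liu. Uniform sampling through the Lov\'asz local lemma. \emph{J. ACM}, 2019.

\bibitem[GN06]{GN06} O.~Gim\'enez and M.~Noy. On the complexity of computing the Tutte polynomial of bicircular matroids. \emph{Combin. Probab. Comput.}, 2006.

\bibitem[G\v{S}V16]{GSV16} A.~Galanis, D.~\v{S}tefankovi\v{c}, and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.}, 2016.

\bibitem[Hel14]{Hel14} T.~Helmuth. Ising model observables and non-backtracking walks. \emph{J. Math. Phys.}, 2014. arXiv:1209.3996.

\bibitem[Hel16]{Hel16} T.~Helmuth. Loop-weighted walk. \emph{Ann. Inst. Henri Poincar\'e D}, 2016. arXiv:1410.3119.

\bibitem[JS93]{JS93} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.}, 1993.

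\bibitem[LL10]{LL10} G.~F. Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[LSS19]{LSS19} J.~Liu, A.~Sinclair, and P.~Srivastava. Fisher zeros and correlation decay in the Ising model. \emph{J. Math. Phys.}, 2019.

\bibitem[Man26]{Man26} R.~L. Mann. Fast algorithms for permanents of permutationally-dominant matrices. arXiv:2611.33485, 2026.

\bibitem[Mia26]{Mia26} T.~Miao. Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold. arXiv:2611.04786, 2026.

\bibitem[Pis81]{Pis81} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\bibitem[SS14]{SS14} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.}, 2014.

\bibitem[SST14]{SST14} A.~Sinclair, P.~Srivastava, and M.~Thurley. Approximation algorithms for two-state anti-ferromagnetic spin systems on bounded degree graphs. \emph{J. Stat. Phys.}, 2014.

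\bibitem[Vie86]{Vie86} G.~X. Viennot. Heaps of pieces, I: basic definitions and combinatorial lemmas. In \emph{Combinatoire \'enum\'erative}, Lecture Notes in Mathematics 1234. Springer, 1986.

\bibitem[Wei06]{Wei06} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.

\bibitem[Wil96]{Wil96} D.~B. Wilson. Generating random spanning trees more quickly than the cover time. In \emph{STOC}, 1996.

\bibitem[YZ26]{YZ26} Y.~Yin and X.~Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741, 2026.

\bibitem[ZLB11]{ZLB11} J.~Zhang, H.~Liang, and F.~Bai. Approximating partition functions of the two-state spin system. \emph{Inform. Process. Lett.}, 2011.

\end{thebibliography}

\end{document}
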